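\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\db}{\,\bar d}
\newcommand{\one}{\mathbf 1}

\title[Phonon damping in the $\beta$-FPUT chain]{Rigorous Derivation of the Phonon Damping Law for the $\beta$-FPUT Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kinetic theory predicts that the normal modes of a lattice with anharmonicity $\beta$ decorrelate in thermal equilibrium on the time scale $\beta^{-2}$. Lukkarinen and Spohn proved this for a lattice Schr\"odinger equation in dimension $d\ge4$. In one dimension the predicted rate is infinite. We find and prove the correct law for the infinite $\beta$-Fermi--Pasta--Ulam--Tsingou chain: as $\beta\to0$, the mode of frequency $\omega$ decorrelates exponentially at the rate $\frac{9}{2\pi}|\omega|\,\beta^2\log(1/\beta)$. The result holds up to any multiple of the lifetime. The damping is pure dephasing, since a wave packet keeps its modulus while its phase performs a Brownian motion. The proof extends the phase renormalization of Wu from the mean of the degenerate interactions to their fluctuations. It rests on operator bounds in Wiener chaos that lose no logarithm.
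\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $\beta$-FPUT model}
In this paper we determine how fast a phonon forgets its initial state in a weakly anharmonic chain at thermal equilibrium. This is the one-dimensional case of the problem that Lukkarinen and Spohn \cite{LS11} treated in dimension $d\ge4$. We work with the infinite $\beta$-Fermi--Pasta--Ulam--Tsingou (FPUT) chain, with no noise and with all interactions kept. In terms of the bond stretches $r_j$ and the momenta $p_j$, $j\in\Z$, it reads
\begin{equation}\label{eq:fput}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}),\qquad V(r)=\frac{r^2}2+\frac{\beta r^4}4,\quad\beta>0 .
\end{equation}

\subsubsection{Normal modes}
Interleave the variables by setting $w_{2j}=p_j$ and $w_{2j+1}=r_j$. For $\beta=0$ the equations become $\dot w_x=w_{x+1}-w_{x-1}$. Hence $\hat w(k)=\sum_xw_xe^{-ikx}$ evolves by the factor $e^{it\omega(k)}$, where
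\[
\omega(k)=2\sin k,\qquad k\in\T=\R/2\pi\Z .
\]
For $0<k<\pi$, $\hat w(k)$ is the normal mode of the chain with wave number $2k$, and $\hat w(-k)$ is its conjugate. We write $\db k=dk/2\pi$.

\subsubsection{The initial data}
Under the Gibbs measure at temperature one all the variables are independent. Each $p_j$ is a standard Gaussian, and each $r_j$ has density proportional to $e^{-V}$. By scaling, a temperature $\mathsf T$ only replaces $\beta$ by $\beta\mathsf T$, so our limit is also the low temperature limit.

Throughout, $w(t)$ is an \emph{equilibrium process}. This means that it solves \eqref{eq:fput} almost surely, that $w(0)$ has the Gibbs law, and that its law is invariant under shifts of $j$ and of $t$. The periodic chains are tight by stationarity, and every limit of them is such a process; see also \cite{LLL}. Our results hold for every equilibrium process.

\subsubsection{The damping law}
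The following computation is formal and is not used in the proofs. To first order, the nonlinearity multiplies every frequency by
\[
c_\beta=1+\tfrac32\beta .
\]
To second order, it damps the mode $k$ at a rate proportional to $\beta^2\omega(k)^2\iint\delta(\Omega)$. Here $\Omega=\omega(k_1)+\omega(k_2)+\omega(k_3)-\omega(k)$ and $k_1+k_2+k_3=k$ modulo $\pi$. When this relation holds modulo $2\pi$,
\begin{equation}\label{eq:factor}
\Omega=8\sin\frac{k_1+k_2}2\,\sin\frac{k_2+k_3}2\,\sin\frac{k_1+k_3}2 .
\end{equation}
The zeros of \eqref{eq:factor} are the \emph{degenerate interactions}, or trivial resonances, in which one of the $k_i$ equals $k$. They form three lines that cross, so $\iint\delta(\Omega)=\infty$. Kinetic theory therefore gives no answer. We will show that the correct time scale and damping rate are
\begin{equation}\label{eq:T}
T=\frac1{\beta^2\log(1/\beta)},\qquad \gamma(k)=\frac{9}{2\pi}|\omega(k)| .
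\end{equation}

\subsection{Statement of the main result}

\begin{theorem}[Damping law]\label{thm:main}
For every $\theta_0>0$ and $y\in\Z$,
\[
\lim_{\beta\to0}\ \sup_{0\le t\le\theta_0T}\ \sum_{x\in\Z}\Big|\E\big[w_x(t)w_y(0)\big]-\int_\T e^{ik(x-y)}\,e^{ic_\beta\omega(k)t-\gamma(k)t/T}\db k\Big|^2=0 .
\]
\end{theorem}

The integral has $\ell^2$ norm of order one, so this is the leading asymptotics. The next theorem identifies the mechanism. Fix $k_0\in(0,\pi)$, and let $\varphi$ be the indicator function of $\{|k-k_0|\le T^{-1/2}\}$, normalized in $L^2(\db k)$. The amplitude of the corresponding wave packet is
\[
\mathsf a(t)=\int_\T\varphi(k)\,e^{-ic_\beta\omega(k)t}\,\hat w(k,t)\db k .
\]

\begin{theorem}[Phase diffusion]\label{thm:phase}
There is an explicit real function $\vartheta(t)$ of the initial data such that, for every $\theta_0>0$,
\[
\lim_{\beta\to0}\ \sup_{0\le t\le\theta_0T}\E\big|\mathsf a(t)-e^{i\vartheta(t)}\mathsf a(0)\big|^2=0 .
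\]
The process $\theta\mapsto\mathsf a(\theta T)$ converges in finite-dimensional distributions to $Z\exp(i\sqrt{2\gamma(k_0)}\,W_\theta)$. Here $Z$ is a standard complex Gaussian and $W$ is an independent standard Brownian motion.
\end{theorem}

At the usual kinetic time, where the limit in \cite{LS11} is nonzero, no correlation is left on average.

\begin{corollary}\label{cor:kin}
For every $\tau_0>0$ and $y\in\Z$,
\[
\lim_{\beta\to0}\int_0^{\tau_0}\sum_{x\in\Z}\big|\E[w_x(\beta^{-2}\tau)w_y(0)]\big|^2\,d\tau=0 .
\]
\end{corollary}

\subsection{Background literature}

\subsubsection{Equilibrium time correlations}
The closest earlier result is \cite{LS11}. For the lattice nonlinear Schr\"odinger equation in $d\ge4$, it proves exponential damping of the two-point function for small kinetic times. Madsen, Nam, Spohn and Tran \cite{MNST} recently applied the same strategy to a weakly interacting Fermi gas. The argument of \cite{LS11} needs a collision kernel that is integrable in time, and in one dimension the kernel decays like $1/t$. Out of equilibrium, Deng and Hani \cite{DH} derived the wave kinetic equation in $d\ge3$.

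\subsubsection{The FPUT chain}
For the Gibbs measure in the thermodynamic limit, packets of mode energies are known to be almost conserved up to times of about $\beta^{-1}$ \cite{MBC,GMMP}. For Gaussian data in a large box, Vassilev \cite{Vas} justified one-dimensional wave kinetic theory up to $T_{\rm kin}^{5/8}$, where $T_{\rm kin}\sim\beta^{-2}$. Wu \cite{Wu} reached this time for a reduced $\beta$-FPUT equation, and Vassilev and Wu \cite{VW} treated the full equation on sub-kinetic times. See \cite{BCM,GLM} for surveys. Those works concern mode energies, on time scales where damping is not yet of order one. The time in \eqref{eq:T} is within one logarithm of $T_{\rm kin}$.

The linearized phonon Boltzmann equation of the chain was studied in \cite{Per,LS08}. There the divergent contributions of the trivial resonances cancel, and long waves exchange energy at the rate $\beta^2|k|^{5/3}$. Theorem \ref{thm:main} shows that amplitudes obey a different and faster law. The frequency factor, and the broadening of spectral lines by trivial and near resonances, were discussed heuristically and numerically in \cite{GLC}. We know of no earlier proof of the damping law in one dimension.

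\subsubsection{Phase renormalization and other tools}
Our starting point is the renormalization of \cite{Wu}. There the mean of the degenerate interactions is removed by a deterministic shift proportional to $\omega(k)$, and the centered part stays in the expansion. We also use the two-vector and three-vector counting scheme of \cite{Vas,Wu}. Random phase renormalizations appear, for a different problem, in \cite{OTW}. Control of the remainder by stationarity comes from \cite{LS11}.

Splitting a generator into creation and annihilation parts is standard for stochastic equations \cite{GP,CET}. For the Liouville equation of wave turbulence, see \cite{RS}. We also borrow Kato smoothing \cite{Kato}, the dyadic decomposition of Christ and Kiselev \cite{CK}, and the remainder argument of rough path theory \cite{Davie,BG}.

\subsection{Overview of the proof}
\begin{enumerate}
\item A change of variables at each site turns the Gibbs measure into white noise. We then remove the deterministic frequency shift, which is a change of time. Up to a negligible error, the generator maps one phonon to three, two to two, or three to one.
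\item We bound the first two Duhamel iterates as operators on polynomials of any degree. The three-vector counting estimate costs one factor of $\log(1/\beta)$. Taking absolute values in the second iterate would cost two, which we cannot afford. We avoid this by integrating exactly over pairs of internal lines.
\item Stationarity and an induction on time scales bound the remainder after two iterates. No higher Feynman diagrams are needed.
\item The logarithm comes entirely from nearly degenerate interactions. On a wave packet they act as multiplication by $i\Theta$, where $\Theta$ is a real quadratic form. This is the fluctuating part of the frequency shift.
\item On $\Theta$ itself these interactions cancel. The random shift can therefore be computed from the initial data, and it is asymptotically Gaussian.
\end{enumerate}

\subsection{Future horizons}
We do not prove the kinetic conjecture of \cite{LS08}, which concerns the energy current at time $\beta^{-2}$. At that time, interactions among wave numbers within $O(\beta)$ of each other are no longer small, and our expansion does not control them. Pinned chains and data out of equilibrium are not treated either.

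\section{Preparations and Main Tools}\label{sec:prep}

We take $\beta$ small and write $\ell=\log(1/\beta)$, so that $\beta^2T=1/\ell$. Norms without a subscript are $L^2$ norms. In a bound by $C^n$, the constant $C$ is independent of $\beta$ and of $n\ge1$.

\subsection{Gaussian coordinates}
Let $\Phi$ be the increasing map that sends the standard Gaussian law to the law of $r_0$. Put $\lambda=1/\Phi'$ and $H_2(\xi)=\xi^2-1$.

\begin{lemma}\label{lem:transport}
We have $V'(\Phi(\xi))=\xi\lambda-\lambda'$ and $|\Phi(\xi)-\xi|\lesssim\beta\langle\xi\rangle^3$. Moreover,
\[
\lambda=c_\beta+\tfrac34\beta H_2+\beta^2\lambda_2,\qquad|\lambda_2|+|\lambda_2'|\lesssim\langle\xi\rangle^4 .
\]
\end{lemma}

\begin{proof}
The first identity is the logarithmic derivative of $e^{-V(\Phi)}\Phi'=\mathrm{const}\cdot e^{-\xi^2/2}$. Caffarelli's theorem \cite{Caf} says that $\Phi$ is $1$-Lipschitz when $V''\ge1$. Since $\Phi$ is odd, we get $\lambda\ge1$ and $|\Phi(\xi)|\le|\xi|$. For $\xi\ge0$,
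\[
\lambda(\xi)e^{-\xi^2/2}=\int_\xi^\infty V'(\Phi(\zeta))e^{-\zeta^2/2}\,d\zeta\le\big(1+\beta(\xi^2+2)\big)e^{-\xi^2/2}.
\]
Thus $0\le\lambda-1\lesssim\beta\langle\xi\rangle^2$, and the bound on $\Phi-\xi$ follows.

Let $N=-\partial_\xi^2+\xi\partial_\xi$. Differentiating the first identity gives $(N+1)\lambda=(1+3\beta\Phi^2)/\lambda$. Therefore
\[
(N+2)(\lambda-1)=\frac{3\beta\Phi^2+(\lambda-1)^2}{\lambda}=3\beta\xi^2+O(\beta^2\langle\xi\rangle^4).
\]
As $(N+2)(\frac32+\frac34H_2)=3\xi^2$, we find $(N+2)\lambda_2=O(\langle\xi\rangle^4)$. The function $\lambda_2$ and its first two derivatives grow polynomially, so we may invert $N+2$ by $\int_0^\infty e^{-2t}e^{-tN}dt$. By Mehler's formula, $e^{-tN}$ preserves the bound $O(\langle\xi\rangle^4)$, and $\partial_\xi e^{-tN}$ preserves it up to a factor $1+t^{-1/2}$.
\end{proof}

Set $u_{2j}=p_j$ and $u_{2j+1}=\Phi^{-1}(r_j)$. At each time the $u_x$ are independent standard Gaussians. The variables $w_x-u_x$ are independent and centered, so
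\begin{equation}\label{eq:wu}
\Big\|\sum_xf_x(w_x-u_x)\Big\|\lesssim\beta\|f\|_{\ell^2}.
\end{equation}
Write $\partial_x=\partial/\partial u_x$ and $d_x=\partial_{x+1}-\partial_{x-1}$. The generator of the dynamics is $\cL[\lambda]=\sum_{x\text{ odd}}\cL_x[\lambda]$, where
\[
\cL_x[\lambda]=\lambda(u_x)(u_{x+1}-u_{x-1})\partial_x-\big(u_x\lambda(u_x)-\lambda'(u_x)\big)d_x .
\]
This expression is linear in $\lambda$.

Let $\cP_n$ be the $L^2$ closure of the complex polynomials of degree at most $n$ in finitely many $u_x$. Let $\|B\|_n$ be the norm of an operator $B:\cP_n\to L^2$. We use hypercontractivity freely \cite{Jan}: $\|F\|_{L^p}\le(p-1)^{n/2}\|F\|$ for $F\in\cP_n$ and $p\ge2$.

\begin{lemma}\label{lem:bounded}
If $|\mu|+|\mu'|\lesssim\langle\xi\rangle^4$, then $\|\cL[\mu]\|_n\le C^n$.
\end{lemma}

\begin{proof}
Write $\cL_x=\cL_x[\mu]$. H\"older's inequality and hypercontractivity give $\|\cL_x\|_n\le C^n$. Let $1-P_x$ be the expectation over $u_{x-1},u_x,u_{x+1}$. Gaussian integration by parts shows that $\cL_x=P_x\cL_xP_x$. For odd $x,y$ with $|x-y|\ge4$, the projection $P_x$ commutes with $\cL_y$. Hence
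\[
|\langle\cL_xF,\cL_yF\rangle|=|\langle\cL_xP_xP_yF,\cL_yP_xP_yF\rangle|\le C^{2n}\|P_xP_yF\|^2 .
\]
For $|x-y|\le2$ we use the bound $C^{2n}\|P_xF\|\|P_yF\|$. A product of Hermite polynomials of total degree at most $n$ is fixed by at most $2n$ of the $P_x$, and the others annihilate it. So $\sum_x\|P_xF\|^2\le2n\|F\|^2$ and $\sum_{x,y}\|P_xP_yF\|^2\le4n^2\|F\|^2$.
\end{proof}

\subsection{Nonlinear frequency shift}
Let $\cL_0=\cL[1]$ be the harmonic generator, and let $A=\frac34\cL[H_2]$. By Lemma \ref{lem:transport}, the mean of the degenerate interactions is the term $(c_\beta-1)\cL_0$. As in \cite{Wu}, it is proportional to the dispersion relation, so a change of time removes it. The process $u(t/c_\beta)$ has generator
\begin{equation}\label{eq:gen}
\cL_0+\beta A+\beta^2R,\qquad R=c_\beta^{-1}\big(\cL[\lambda_2]-\tfrac32A\big),\qquad\|A\|_n+\|R\|_n\le C^n .
\end{equation}

\subsection{Chaos expansion of the generator}\label{sec:chaos}
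For $f\in L^2(\T^n)$, let $I_n(f)$ be the Wick polynomial
\[
I_n(f)=\int f(k_1,\dots,k_n):\!\hat u(k_1)\cdots\hat u(k_n)\!:\db k_1\cdots\db k_n .
\]
It depends only on the symmetrization $\mathrm{sym}f$, and $\|I_n(f)\|^2=n!\,\|\mathrm{sym}f\|^2$. The operator $\cL_0$ multiplies $f$ by $i\sum_j\omega(k_j)$. A \emph{fiber} is the set of pairs, or of triples, of wave numbers with a given sum. It carries the uniform probability measure. The \emph{energy} $E$ of a pair or triple is the sum of its frequencies.

Let $\partial_x^*=u_x-\partial_x$ and $d_x^*=\partial^*_{x+1}-\partial^*_{x-1}$. Expanding the Hermite polynomials in $\partial_x^*$ and $\partial_x$, and omitting the index $x$, we get
\[
A=\frac34\sum_{x\text{ odd}}\Big[(d^*\partial^{*2}\partial-\partial^{*3}d)+2(d^*\partial^*\partial^2-\partial^{*2}\partial d)+(d^*\partial^3-\partial^*\partial^2d)\Big].
\]
We have $[\cL_0,\partial^*_x]=d_x^*$ and $[\cL_0,\partial_x]=d_x$. So the first and last groups add up to
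\[
A_++A_-+\frac14\Big[\cL_0,\sum_{x\text{ odd}}(\partial^{*3}\partial-\partial^*\partial^3)\Big],\qquad A_+=-\sum_{x\text{ odd}}\partial^{*3}d,\qquad A_-=-A_+^* .
\]
The indicator of the odd sites is $\frac12(1-e^{i\pi x})$. Consequently $A_+$ acts on each variable of a kernel in turn, by
\begin{equation}\label{eq:aplus}
(a_+f)(k_1,k_2,k_3)=\frac i2\sum_{\sigma\in\{0,\pi\}}e^{i\sigma}(\omega f)(k_1+k_2+k_3+\sigma).
\end{equation}
Likewise $A_-$ acts on each ordered triple of variables by $a_-=-a_+^*$. We call $\sigma=0$ the \emph{normal} channel and $\sigma=\pi$ the \emph{umklapp} channel.

The middle group equals $\frac34\sum([\cL_0,\partial^{*2}]\partial^2-\partial^{*2}[\cL_0,\partial^2])$. It replaces a pair with energy $E$ by a pair with energy $E'$, and shifts their sum by $\sigma\in\{0,\pi\}$. In each channel its kernel is a constant times $E+E'$. Now
\[
\big|E+E'-2\,\mathrm{sgn}(E)|EE'|^{1/2}\big|\le2|E-E'| .
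\]
Let $A_0$ be obtained by replacing $E+E'$ with $2\,\mathrm{sgn}(E)|EE'|^{1/2}$. The difference is the commutator of $\cL_0$ with a pair operator whose kernel is bounded. Altogether,
\begin{equation}\label{eq:split}
A=A_++A_0+A_-+[\cL_0,S],\qquad\|A_\pm\|_n+\|A_0\|_n+\|S\|_n\le C^n .
\end{equation}
In each channel, $A_0$ has the form $\cC'^*\cC$. Here $\cC$ and $\cC'$ integrate two variables over their fiber against a weight of modulus $|E|^{1/2}$.

When we pass between operators on $\cP_n$ and operators on specified variables of a kernel, the combinatorial factors are polynomial in $n$. We absorb them in $C^n$.

\subsection{The iterates and the remainder}
For $F\in\cP_n$, define the random variable
\[
U_tF=(e^{-t\cL_0}F)\big(u(t/c_\beta)\big).
\]
The group $e^{t\cL_0}$ is composition with an orthogonal linear map. By stationarity, $U_t$ therefore preserves products and distributions, and in particular all $L^p$ norms.

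For an operator $B$, write $B(\tau)=e^{\tau\cL_0}Be^{-\tau\cL_0}$. Then \eqref{eq:gen} gives
\begin{equation}\label{eq:duhamel}
\Big\|U_t-U_s-\beta\int_s^tU_\tau A(\tau)\,d\tau\Big\|_n\le C^n\beta^2(t-s).
\end{equation}
Indeed, the chain rule applies to polynomials in finitely many variables, and it extends to $\cP_n$ by Lemma \ref{lem:bounded}. Define the first two iterates and the remainder by
\begin{gather*}
B_1[s,t]=\beta\int_s^tA(\tau)\,d\tau,\qquad B_2[s,t]=\beta^2\iint_{s<\tau'<\tau<t}A(\tau')A(\tau)\,d\tau'd\tau,\\
\cR_{s,t}=U_t-U_s\big(1+B_1[s,t]+B_2[s,t]\big).
\end{gather*}
Since $A$ is a vector field, $B_1$ satisfies the Leibniz rule.

\subsection{The choice of the random phase}\label{sec:phase}
Fix $k_0\in(0,\pi)$ and $\theta_0$. Implicit constants that involve the objects of this subsection may depend on both. The symbol $o(1)$ denotes a quantity whose norm tends to zero as $\beta\to0$, uniformly for times in $[0,\theta_0T]$. Put
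\[
\delta=T^{-1/2},\qquad\varkappa=\tfrac1{10}\min(k_0,\pi-k_0),\qquad J=\{k\in(-\pi,\pi):\ \big||k|-k_0\big|\le2\varkappa\}.
\]
Let $v=\omega'$ be the group velocity, and let
\[
e_{s,t}(\Omega)=\int_s^te^{i\tau\Omega}d\tau,\qquad[\Omega]_h=h^{-1}+|\Omega| .
\]
For $0\le s<t\le\theta_0T$, integration by parts gives
\begin{equation}\label{eq:e}
|e_{s,t}(\Omega)|\lesssim\frac1{[\Omega]_T},\qquad|e_{s,t}(\Omega+\Omega')-e_{s,t}(\Omega)|\lesssim\frac{T|\Omega'|}{[\Omega]_T}.
\end{equation}

We write a pair of wave numbers as $(q+\frac y2,-q+\frac y2)$; this change of variables has Jacobian one. The nearly degenerate interactions of a phonon $k\in J$ are described by the following set and kernel:
\begin{gather*}
\cF(k)=\big\{(q,y):\ |y|\le\delta/\ell,\ \ \ell\delta\le\big|q-|k|\big|\le\varkappa\big\},\\
g_{s,t}(k;q,y)=3\beta\,\omega(k)\,\one_{\cF(k)}(q,y)\,e_{s,t}\big(y(v(q)-v(k))\big).
\end{gather*}
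We regard $g_{s,t}(k)$ as a function of the pair. Note that $g_{s,t}(-k)=-g_{s,t}(k)$. The packet and its random phase are
\[
a=I_1(\varphi),\qquad\Theta_{s,t}=I_2\big(g_{s,t}(k_0)\big).
\]
The phase is real, because $y\mapsto-y$ conjugates the kernel. It is also additive: $\Theta_{s,t}=\Theta_{s,t_1}+\Theta_{t_1,t}$.

\begin{lemma}\label{lem:theta}
Uniformly in $k\in J$, the following hold.
\begin{enumerate}
\item[(i)] $\|g_{s,t}(k)\|\lesssim1$, and $\E\,\Theta_{s,t}^2=2\gamma(k_0)(t-s)/T+o(1)$.
\item[(ii)] $\Theta_{s,t}=\sum G_{xx'}:\!u_xu_{x'}\!:$, where $G$ is real and symmetric with operator norm $o(1)$.
\item[(iii)] Let $\tilde g(k;q,y)$ be the supremum of $|g_{s,t}(\tilde k;\tilde q,y)-g_{s,t}(k;q,y)|$ over $|\tilde k-k|+|\tilde q-q|\le4\delta$. Then $\|\tilde g(k)\|=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=q-|k|$ and $\Delta=v(q)-v(k)$. Then $|\Delta|\sim|b|$ and $|\Delta|=|\omega(k)b|+O(b^2)$.

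(i) By Plancherel,
\[
\int_{|y|\le\delta/\ell}|e_{s,t}(y\Delta)|^2dy=\frac{2\pi(t-s)}{|\Delta|}+O\Big(\frac{\ell}{\delta\Delta^2}\Big).
\]
Integrate over $\ell\delta\le|b|\le\varkappa$. The error contributes $O(T)$, and $\int db/|b|=2\ell(1+o(1))$. Thus
\[
\|g_{s,t}(k)\|^2=\frac9\pi|\omega(k)|\,\beta^2\ell\,(t-s)+o(1).
\]
The kernel $g_{s,t}(k_0)$ and its transpose have disjoint supports, so $\E\,\Theta_{s,t}^2=\|g_{s,t}(k_0)\|^2$.

(ii) The kernel is $O(\beta T)$ and is supported in $|k_1+k_2|\le\delta/\ell$. Schur's test bounds the operator norm by $C\beta T^{1/2}/\ell$.

(iii) The argument of $e_{s,t}$ changes by $O(\delta^2/\ell)$. The indicator changes only when $|b|$ is within $4\delta$ of $\ell\delta$ or of $\varkappa$. By \eqref{eq:e}, $\tilde g\lesssim\beta/[yb]_T$ on these layers, and $\tilde g\lesssim\beta/(\ell[yb]_T)$ on the rest of $\cF(k)$. Since $\int[yb]_T^{-2}dy\lesssim T/|b|$, we get $\|\tilde g(k)\|^2\lesssim\beta^2T/\ell$.
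\end{proof}

\section{Main Estimates}

\subsection{Bounds on the iterates and the remainder}

\begin{proposition}\label{prop:iter}
If $0<h=t-s\le T$, then
\[
\|B_1[s,t]\|_n\le C^n(h/T)^{1/2},\qquad\|B_2[s,t]\|_n\le C^n\,h/T .
\]
\end{proposition}

\begin{proposition}\label{prop:rem}
If $0<h=t-s\le T$, then
\[
\|\cR_{s,t}\|_n\le C^n\Big((h/T)^{3/2}+\frac{h}{T\ell}\Big).
\]
\end{proposition}

\subsection{The degenerate interactions}

\begin{proposition}\label{prop:deg}
Let $[s,t]$ and $[s',t']$ lie in $[0,\theta_0T]$, with $t-s\le T$. Write $B_i=B_i[s,t]$, $\Theta=\Theta_{s,t}$ and $\Theta'=\Theta_{s',t'}$. Then
\[
B_1a=i\Theta a+o(1),\qquad B_2a=-\tfrac12\Theta^2a+o(1),\qquad B_1\Theta'=o(1),\qquad B_2\Theta'=o(1).
\]
\end{proposition}

\subsection{Plan for the rest of the paper}
Section \ref{sec:count} contains the counting estimates. We prove Propositions \ref{prop:iter} and \ref{prop:deg} in Section \ref{sec:iter}, and Proposition \ref{prop:rem} in Section \ref{sec:rem}. Section \ref{sec:main} proves the results stated in the introduction.

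\section{Counting Estimates}\label{sec:count}

On the fiber of pairs with sum $K$, the energy is distributed as $m\cos q$, where $q$ is uniform and $m=4|\sin(K/2)|$. The average of $e^{i\tau E}$ over this fiber is the Bessel function $J_0(m\tau)$. Define
\[
b_s(m,\mathsf e)=\int_0^se^{i\tau\mathsf e}J_0(m\tau)\,d\tau,\qquad L_h(x)=\frac h{1+h^2x^2}.
\]
Note that $[x]_h^{-2}\le hL_h(x)$.

\begin{lemma}\label{lem:bubble}
For $s>0$ and $\mathsf e\in\R$,
\begin{equation}\label{eq:bubble}
|b_s(m,\mathsf e)|+\int L_s(\mathsf e+m\cos q)\db q\lesssim\min\Big(s,\ (s/m)^{1/2},\ |\mathsf e^2-m^2|^{-1/2}\Big).
\end{equation}
If $|\mathsf e|<m$ and $ms\ge1$, then
\begin{equation}\label{eq:tail}
\big|b_s(m,\mathsf e)-(m^2-\mathsf e^2)^{-1/2}\big|\lesssim(ms)^{-1/2}(m-|\mathsf e|)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We use $|J_0|\le1$, and $J_0(x)=(2/\pi x)^{1/2}\cos(x-\frac\pi4)+O(x^{-3/2})$ for $x\ge1$. These give the first two bounds on $b_s$.

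For the third, suppose first that $|\mathsf e|\ge2m$. Integrating in $\tau$ before averaging over $q$ gives $O(1/|\mathsf e|)$. If $|\mathsf e|\le2m$, the range $\tau\le1/m$ and the error term contribute $O(1/m)$. The main term contributes $O((m||\mathsf e|-m|)^{-1/2})$, because $|\int e^{i\tau\xi}\tau^{-1/2}d\tau|\lesssim|\xi|^{-1/2}$ on every interval. Both are $O(|\mathsf e^2-m^2|^{-1/2})$.

The Lorentzian integral equals $\mathrm{Re}\,s^{-1}\int_0^\infty e^{-s'/s}b_{s'}\,ds'$, so it obeys the same bounds. Finally, $b_\infty=(m^2-\mathsf e^2)^{-1/2}$ for $|\mathsf e|<m$. One integration by parts in the main term of the tail gives \eqref{eq:tail}.
\end{proof}

Since $|E|\le m\le4$ on a fiber of pairs, \eqref{eq:bubble} has the following consequence.

\begin{proposition}[Two-vector counting]\label{prop:two}
On every fiber of pairs, $\int|E|\,L_h(E-E_0)\lesssim h^{1/2}$, uniformly in $E_0\in\R$ and $h>0$.
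\end{proposition}

\begin{proposition}[Three-vector counting]\label{prop:three}
For $P\in\T$ and $E_0\in\R$, let
\[
Q(x)=(E_0-\omega(x))^2-16\sin^2\frac{P-x}2 .
\]
Uniformly in $P$, $E_0$ and $h>0$,
\begin{equation}\label{eq:Q}
\int_\T\big(|\omega(x)|+|\omega(P)|\big)\min\big(h,|Q(x)|^{-1/2}\big)\db x\lesssim\log(2+h).
\end{equation}
Consequently, on the fiber $k_1+k_2+k_3=P$,
\begin{equation}\label{eq:three}
\int\big(|\omega(k_1)|+|\omega(P)|\big)L_h(E-E_0)\lesssim\log(2+h).
\end{equation}
\end{proposition}

\begin{proof}
The bound \eqref{eq:three} follows from \eqref{eq:Q} and \eqref{eq:bubble} with $x=k_1$. The bound \eqref{eq:Q} is trivial if $|E_0|\ge10$, so assume $|E_0|\le10$. Put $Y=E_0-\omega(x)$ and $\psi=(P-x)/2$. Then
\begin{equation}\label{eq:Qder}
\begin{gathered}
Q=Y^2-16\sin^2\psi,\qquad Q'=-4Y\cos x+16\sin\psi\cos\psi,\\
Q+Q''=Y^2+4Y\sin x-8\sin^2x .
\end{gathered}
\end{equation}
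The weight in \eqref{eq:Q} is $O(\rho)$, where $\rho=\max(|\sin x|,|\sin\psi|)$. We claim that
\begin{equation}\label{eq:rho}
\rho^2\lesssim|Q|^{1/2}+|Q'|^{2/3}+|Q''| .
\end{equation}
Suppose that $\rho>0$ and that each term on the right is at most $\epsilon\rho^2$, with $\epsilon$ small.

If $|\sin\psi|\le\rho/10$, then $|Y|\le\rho/2$ and $|\sin x|=\rho$. This gives $|Q+Q''|\ge5\rho^2$, a contradiction. So $|\sin\psi|\ge\rho/10$. Adding $\pi$ to $\psi$ if necessary, we have $Y\sin\psi\ge0$, and hence $Y=4\sin\psi+O(\epsilon^2\rho^3)$. The bound on $Q'$ now gives $\cos\psi=\cos x+O(\epsilon\rho^2)$. Therefore $\sin\psi=\pm\sin x+O(\epsilon\rho)$, and
\[
Q+Q''=(8\pm16)\sin^2x+O(\epsilon\rho^2),\qquad|\sin x|\ge\rho/2 .
\]
This is again a contradiction, and \eqref{eq:rho} follows.

The function $e^{2ix}Q(x)$ is a quartic polynomial in $e^{ix}$ with leading coefficient $-1$ and bounded coefficients. Let $D(x)\lesssim1$ be the distance from $e^{ix}$ to the nearest root. Factorization gives
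\[
|Q|\ge D^4,\qquad|Q'|\lesssim|Q|/D,\qquad|Q''|\lesssim|Q|/D^2 .
\]
So the right side of \eqref{eq:rho} is $O(|Q|/D^2)$. The integrand in \eqref{eq:Q} is therefore $O(\min(h,1/D))$.
\end{proof}

For $k\in J$, the logarithm occurs only in the normal channel and only in the real part.

\begin{lemma}\label{lem:nolog}
Let $k\in J$ and $\sigma\in\{0,\pi\}$. For $x\in\T$, put $m=4|\sin\frac{k+\sigma-x}2|$ and $\mathsf e=\omega(x)-\omega(k)$.
\begin{enumerate}
\item[(i)] If $\sigma=\pi$, then $\int|\mathsf e^2-m^2|^{-1/2}\db x\lesssim1$.
\item[(ii)] In both channels, for $0<s_1,s_2\le T$ and $s_0=\min(s_1,s_2)$,
\[
\int\big|b_{s_1}(m,\mathsf e)-\overline{b_{s_2}(m,\mathsf e)}\big|\db x\lesssim1+\log(T/s_0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $\mathsf e^2-m^2=Q(x)$, with $P=k+\pi$ and $E_0=\omega(k)$. By compactness of $J$, it suffices to exclude $Q=Q'=0$. At such a point we may choose $\psi$ so that $Y=4\sin\psi$. By \eqref{eq:Qder}, either $\psi\in\pi\Z$ or $\psi=\pm x$ modulo $2\pi$. Since $E_0=-2\sin(x+2\psi)$, the relation $Y=4\sin\psi$ reads
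\[
2\sin\psi+\sin x+\sin(x+2\psi)=0 .
\]
The left side equals $2\sin x$, $(6-4\sin^2x)\sin x$ or $-2\sin x$ in the three cases. So $\sin x=\sin\psi=0$, and then $\sin k=0$. This is impossible for $k\in J$.

(ii) The umklapp case follows from (i) and \eqref{eq:bubble}. For $\sigma=0$, put $z=|\sin\frac{k-x}2|$ and $z'=|\sin\frac{k+x}2|$. Then
\[
m=4z,\qquad m^2-\mathsf e^2=16z^2z'^2,\qquad m-|\mathsf e|\sim zz'^2,\qquad z+z'\gtrsim1 .
\]
Where $s_0zz'^2\ge1$, the real main terms in \eqref{eq:tail} cancel. The integrand is then $O(s_0^{-1/2}z^{-3/2}z'^{-2})$, whose integral over this region is $O(1)$.

The remaining region consists of a part where $z'\gtrsim1$ and $z\lesssim1/s_0$, and a part where $z\gtrsim1$ and $z'\lesssim s_0^{-1/2}$. By \eqref{eq:bubble}, the integrand is $O(\min(T,1/z))$ on the first and $O(\min(T^{1/2},1/z'))$ on the second. Both integrals are $O(1+\log(T/s_0))$.
\end{proof}

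\begin{corollary}[Smoothing]\label{cor:smooth}
Let $I$ be an interval with $|I|\le T$, and let $F$ and $F(\tau)$ belong to $\cP_n$. Then
\begin{equation}\label{eq:smooth}
\begin{aligned}
\int_I\|A_-(\tau)F\|^2d\tau&\le C^n\ell\,\|F\|^2,\\
\Big\|\int_IA_+(\tau)F(\tau)\,d\tau\Big\|^2&\le C^n\ell\int_I\|F(\tau)\|^2d\tau .
\end{aligned}
\end{equation}
The same bounds hold for $a_\mp$ acting on specified variables. If the $I_j\subset I$ are disjoint intervals of length $h'$, then
\begin{equation}\label{eq:smooth0}
\sum_j\Big\|\int_{I_j}A_0(\tau)F\,d\tau\Big\|^2\le C^n(h'|I|)^{1/2}\|F\|^2,
\end{equation}
and the same holds for $A_0^*$.
\end{corollary}

\begin{proof}
Let $h=|I|$. Majorize $\one_I$ by a constant times $e^{-|\tau-\tau_I|/h}$, where $\tau_I$ is the center of $I$. The Fourier transform of this function has modulus $2L_h$. For functions $f$ and $\mathsf w$ on a fiber, Cauchy--Schwarz then gives
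\[
\int_I\Big|\int\mathsf w\,f\,e^{-i\tau E}\Big|^2d\tau\lesssim\int|f|^2\cdot\sup_{E_0}\int|\mathsf w|^2L_h(E-E_0).
\]
The other variables of a kernel only contribute a phase.

For $A_-$ the weight is $\omega(P)$, so \eqref{eq:three} gives the first bound in \eqref{eq:smooth}. The second is its dual. For $\cC$ and $\cC'$, Proposition \ref{prop:two} gives
\[
\int_I\|\cC e^{-\tau\cL_0}F\|^2d\tau\le C^nh^{1/2}\|F\|^2 .
\]
Apply the dual of this bound for $\cC'$ on each $I_j$, sum over $j$, and apply the bound for $\cC$ on $I$. This proves \eqref{eq:smooth0}. The adjoint has the same form.
\end{proof}

\section{The Iterates}\label{sec:iter}

For $\mu,\mu'\in\{+,0,-\}$, define $B_1^\mu$ and $B_2^{\mu\mu'}$ by replacing $A$ with $A_\mu$ in $B_1$, and $A(\tau')A(\tau)$ with $A_\mu(\tau')A_{\mu'}(\tau)$ in $B_2$. The commutator in \eqref{eq:split} is the total derivative $\frac d{d\tau}S(\tau)$. Integrating it exactly, we get for $h=t-s$
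\begin{equation}\label{eq:S}
\Big\|B_1-\sum B_1^\mu\Big\|_n\le C^n\beta,\qquad\Big\|B_2-\sum B_2^{\mu\mu'}\Big\|_n\le C^n\beta^2h .
\end{equation}

\subsection{Bounds on the iterates}

\begin{proof}[Proof of Proposition \ref{prop:iter}]
For $h\le1$ it is enough that $A$ is bounded. For $h\ge1$ the errors in \eqref{eq:S} are acceptable. It remains to bound $B_1^\mu$ and $B_2^{\mu\mu'}$.

\emph{Step 1: the first iterate.} Corollary \ref{cor:smooth} gives
\begin{equation}\label{eq:B1}
\|B_1^\pm\|_n\le C^n\beta(h\ell)^{1/2},\qquad\|B_1^0\|_n\le C^n\beta h^{1/2}.
\end{equation}

\emph{Step 2: the terms with $\mu=+$ or $\mu'=-$.} We have
\begin{equation}\label{eq:outer}
B_2^{+\mu'}=\beta\int_s^tA_+(\tau')B_1^{\mu'}[\tau',t]\,d\tau',\qquad B_2^{\mu-}=\beta\int_s^tB_1^\mu[s,\tau]A_-(\tau)\,d\tau .
\end{equation}
By \eqref{eq:smooth} and \eqref{eq:B1}, both have norm at most $C^n\beta^2h\ell$. The bound improves to $C^n\beta^2h\ell^{1/2}$ if the other index is $0$.

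\emph{Step 3: the terms $(0,0)$, $(0,+)$ and $(-,0)$.} Up to a null set, the triangle $\{s<\tau'<\tau<t\}$ is a disjoint union of squares $I\times I'$. Here $I$ and $I'$ are the left and right halves of a dyadic subinterval of $[s,t]$. The squares of side $h'=2^{-j}h$ contribute $\sum_IB_1^\mu[I]B_1^{\mu'}[I']$, and
\[
\Big|\Big\langle\sum_IB_1^\mu[I]B_1^{\mu'}[I']F,F'\Big\rangle\Big|\le\Big(\sum_I\|B_1^{\mu'}[I']F\|^2\Big)^{1/2}\Big(\sum_I\|B_1^\mu[I]^*F'\|^2\Big)^{1/2}.
\]
Take $F$ and $F'$ of norm one. A factor with index $0$ is at most $C^n\beta(h'h)^{1/4}$ by \eqref{eq:smooth0}. A factor with index $\pm$ is at most $C^n\beta(h\ell)^{1/2}$ by \eqref{eq:B1}. At least one index is $0$, so the sum over $j$ converges. Together with Step 2, this shows that
\begin{equation}\label{eq:B20}
\|B_2^{\mu\mu'}\|_n\le C^n\beta^2h\ell^{1/2}\qquad\text{whenever $\mu=0$ or $\mu'=0$.}
\end{equation}

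\emph{Step 4: the term $(-,+)$.} First $a_+$ replaces a variable $k$ by three new variables. Then $a_-$ replaces three variables by one, which we call $k'$. Let $\nu$ be the number of new variables that $a_-$ uses, and fix the two channels. Let $\Omega$ and $\Omega'$ be the changes of energy at the two vertices. The integrand is then a constant times
\[
\beta^2\omega(k)\omega(k')\,e^{i\tau\Omega+i\tau'\Omega'}.
\]
We use Schur's test in the following form. A kernel bounded by $K_1K_2$ defines an operator of norm at most
\[
\Big(\sup_{\rm input}\int_{\rm output}K_1^2\Big)^{1/2}\Big(\sup_{\rm output}\int_{\rm input}K_2^2\Big)^{1/2}.
\]
In each case we show that the norm is $O(\beta^2h\ell)$.

\emph{Case $\nu=0$.} The two operators act on different variables and commute. We move $a_+$ to the left and argue as in Step 2.

\emph{Case $\nu=1$.} The input is $(k,j_1,j_2)$. The vertices are $k\to(k_1,k_2,k_3)$ and $(k_3,j_1,j_2)\to k'$. The output is $(k_1,k_2,k')$. Integrate first in the time that carries the larger of $|\Omega|$ and $|\Omega'|$. This gives
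\[
\Big|\iint_{s<\tau'<\tau<t}e^{i\tau\Omega+i\tau'\Omega'}\Big|\lesssim\frac1{[\Omega]_h[\Omega']_h}+\frac1{[\Omega+\Omega']_h^2}.
\]
For the first term take $K_1=|\omega(k)|/[\Omega]_h$ and $K_2=|\omega(k')|/[\Omega']_h$. With the input fixed, $(k_1,k_2,k_3)$ ranges over a fiber whose sum is $k$ modulo $\pi$. With the output fixed, $(k_3,j_1,j_2)$ ranges over a fiber whose sum is $k'$ modulo $\pi$. Both integrals are $O(h\ell)$ by \eqref{eq:three} with the weight $\omega(P)$.

For the second term take $K_1=|\omega(k')|/[\Omega+\Omega']_h$ and $K_2=|\omega(k)|/[\Omega+\Omega']_h$. Now $\Omega+\Omega'$ is the energy of the output minus that of the input. With either triple fixed, the other ranges over a fiber. Both integrals are $O(h\ell)$ by \eqref{eq:three} with the weight $\omega(k_1)$.

\emph{Case $\nu=2$.} The input is $(k,j)$. The vertices are $k\to(k_1,k_2,k_3)$ and $(k_2,k_3,j)\to k'$. The output is $(k_1,k')$. The sum $\Omega+\Omega'$ does not depend on the internal pair $(k_2,k_3)$. Integrate over this pair, and then over $\tau$. The kernel becomes a constant times
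\begin{equation}\label{eq:nu2}
\beta^2\omega(k)\omega(k')\int_s^te^{i\tau'(\Omega+\Omega')}\,b_{t-\tau'}(m,\mathsf e)\,d\tau',
\end{equation}
where $m=4|\sin\frac{k+\sigma-k_1}2|$, $\mathsf e=\omega(k_1)-\omega(k)$, and $\sigma$ is the channel of $a_+$. By \eqref{eq:bubble}, this is
\[
O\Big(\beta^2h\,|\omega(k)|\min\big(h,|\mathsf e^2-m^2|^{-1/2}\big)\Big).
\]
With the input fixed, we integrate over $k_1$ and use \eqref{eq:Q} with $x=k_1$ and $P=k+\sigma$. With the output fixed, we integrate over $k$ and use \eqref{eq:Q} with $x=k$ and $P=k_1+\sigma$. Both integrals are $O(\beta^2h\ell)$.

\emph{Case $\nu=3$.} Up to a shift by $\pi$, the operator is a multiplier. The multiplier is the integral of \eqref{eq:nu2} over $k_1$, which we have just bounded.

Since $\beta^2\ell=1/T$, the proposition follows.
\end{proof}

\subsection{Reduction to the degenerate interactions}
From now on, $[s,t]$ is as in Proposition \ref{prop:deg}. We write an output triple of $a_+$ as a wave number $k_3$ together with a pair $(q,y)$.

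\begin{lemma}\label{lem:forward}
Define $(\Gamma f)(k_3;q,y)=i\,g_{s,t}(k_3+y;q,y)\,f(k_3+y)$. Then the operator
\[
\mathrm{sym}\Big(\beta\int_s^ta_+(\tau)\,d\tau-\Gamma\Big):L^2(J)\to L^2(\T^3)
\]
has norm $o(1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:aplus}, the first operator multiplies $f(k)$ by $\pm\frac i2\beta\omega(k)e_{s,t}(\Omega)$ on the fiber with sum $k+\sigma$. So we may discard any part of these fibers on which $\int[\Omega]_T^{-2}=o(T\ell)$, uniformly in $k\in J$. The whole umklapp fiber contributes $O(T)$, by \eqref{eq:bubble} and Lemma \ref{lem:nolog}(i).

In the normal channel, let $z_1\le z_2\le z_3$ be the distances of the three sums $k_i+k_j$ to $2\pi\Z$. These sums add up to $2k$, so $z_3\gtrsim1$. By \eqref{eq:factor}, $|\Omega|\sim z_1z_2$.

The six images of $\cF(k)$ under permutations of the triple are disjoint, because the three distances are strictly ordered on $\cF(k)$. Outside these images one of the following holds:
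\[
z_2\le2\ell\delta,\qquad\text{or}\quad z_2\ge\varkappa/2,\qquad\text{or}\quad z_1>\delta/\ell\ \text{ and }\ z_2>2\ell\delta .
\]
Over these regions, $\iint[z_1z_2]_T^{-2}dz_1dz_2$ is $O(T\log\ell)$, $O(T)$ and $O(T)$ respectively. We discard them.

After symmetrization, the six images contribute six times as much as $\cF(k)$. This produces the coefficient $3i\beta\omega(k)$. On $\cF(k)$ we have $\Omega=y(v(q)-v(k))+O(y^2)$ and $Ty^2\le\ell^{-2}$. By \eqref{eq:e}, dropping the term $O(y^2)$ changes the operator by $o(1)$.
\end{proof}

\begin{lemma}\label{lem:area}
Let $F=I_n(f)$, where $n\le2$, $\|f\|\lesssim1$, and $f$ is supported in $J^n$. Then
\[
B_2^{-+}F=\tfrac12B_1^-B_1^+F+o(1).
\]
\end{lemma}

\begin{proof}
We have
\[
2B_2^{-+}-B_1^-B_1^+=\beta^2\iint_{[s,t]^2}\mathrm{sgn}(\tau-\tau')A_-(\tau')A_+(\tau)\,d\tau'd\tau .
\]
Since $n\le2$, only the cases $\nu=2$ and $\nu=3$ of Step 4 occur. The kernel is \eqref{eq:nu2} with $b_{t-\tau'}$ replaced by $b_{t-\tau'}-\overline{b_{\tau'-s}}$.

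With the input fixed in $J^n$, Lemma \ref{lem:nolog}(ii) bounds its integral over $k_1$ by
\[
C\beta^2\int_s^t\Big(1+\log\frac T{\min(t-\tau',\tau'-s)}\Big)d\tau'\lesssim\beta^2T .
\]
This settles $\nu=3$. For $\nu=2$, the integral with the output fixed is $O(\beta^2T\ell)$, as in Step 4. The norm is therefore $O(\beta^2T\ell^{1/2})=O(\ell^{-1/2})$.
\end{proof}

\subsection{The action on the packet and on its phase}

\begin{proof}[Proof of Proposition \ref{prop:deg}]
By \eqref{eq:S}, \eqref{eq:B1} and \eqref{eq:B20}, all terms containing $S$ or $A_0$ are $o(1)$. Also, $A_-$ vanishes on $\cP_2$. So for $F\in\{a,\Theta'\}$,
\begin{equation}\label{eq:reduce}
B_1F=B_1^+F+o(1),\qquad B_2F=B_2^{++}F+B_2^{-+}F+o(1).
\end{equation}
Write $g=g_{s,t}$, and let $\tilde g$ be as in Lemma \ref{lem:theta}(iii).

\emph{Step 1: $B_1a$.} By Lemma \ref{lem:forward}, $B_1^+a=I_3(\Gamma\varphi)+o(1)$. On the support of $\Gamma\varphi$ we have $|k_3+y-k_0|\le\delta$. Replacing $g(k_3+y)$ by $g(k_0)$ therefore costs at most $\|\tilde g(k_0)\|=o(1)$. Next, $\|\varphi(\cdot+y)-\varphi\|^2\lesssim1/\ell$ for $|y|\le\delta/\ell$. So we may replace $\varphi(k_3+y)$ by $\varphi(k_3)$.

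What remains is $i$ times the Wick product of $\Theta$ and $a$. It differs from the ordinary product by a contraction, which is $o(1)$ by Lemma \ref{lem:theta}(ii). Hence $B_1a=i\Theta a+o(1)$.

\emph{Step 2: $B_1\Theta'$.} Let $f(k_1,k_2)$ be the kernel $g_{s',t'}(k_0)$ of $\Theta'$. It is supported in $J^2\cap\{|k_1+k_2|\le\delta/\ell\}$. Applying Lemma \ref{lem:forward} to each variable gives $B_1^+\Theta'=iI_4(H)+o(1)$, where
\[
H(k_1,k_2;q,y)=g(k_1+y;q,y)f(k_1+y,k_2)+g(k_2+y;q,y)f(k_1,k_2+y).
\]
In the first term, replace $g(k_1+y)$ by $g(k_1)$. The error is at most $\tilde g(k_1+y;q,y)|f(k_1+y,k_2)|$.

In the second term, $k_2+y$ is within $\delta/\ell$ of $-k_1$, and $g$ is odd in its first argument. Replace $g(k_2+y)$ by $-g(k_1)$. The error is at most $\tilde g(k_1;q,y)|f(k_1,k_2+y)|$.

After a translation in $k_1$ or $k_2$, both errors have norm at most $\sup_{k\in J}\|\tilde g(k)\|\,\|f\|=o(1)$. We are left with
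\[
g(k_1;q,y)\big[f(k_1+y,k_2)-f(k_1,k_2+y)\big].
\]
The two pairs in the bracket have the same sum, and their relative wave numbers differ by $y$. So the bracket is at most $\tilde f(k_1,k_2+y)$, where $\tilde f$ is the majorant of Lemma \ref{lem:theta}(iii) for $g_{s',t'}(k_0)$. The norm is at most $\sup_{k\in J}\|g(k)\|\,\|\tilde f\|=o(1)$. Hence $B_1\Theta'=o(1)$.

\emph{Step 3: $B_2\Theta'$.} Step 2 holds uniformly on subintervals of $[s,t]$. By \eqref{eq:outer} and \eqref{eq:smooth}, $B_2^{++}\Theta'=o(1)$. By Lemma \ref{lem:area} and \eqref{eq:B1}, $B_2^{-+}\Theta'=o(1)$.

\emph{Step 4: $B_2a$.} Let $I$ and $I'$ be subintervals of $[s,t]$. Steps 1 and 2, the Leibniz rule and hypercontractivity give
\begin{equation}\label{eq:BB}
B_1[I]B_1[I']a=iB_1[I](\Theta_{I'}a)+o(1)=-\Theta_I\Theta_{I'}a+o(1).
\end{equation}
The right side is symmetric in $I$ and $I'$. Projecting on the fifth chaos, we obtain $[B_1^+[I],B_1^+[I']]a=o(1)$.

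Split $[s,t]$ into $M$ consecutive intervals $I_j$ of equal length. Then
\[
2B_2^{++}-(B_1^+)^2=\sum_{i<j}\big[B_1^+[I_i],B_1^+[I_j]\big]+\sum_j\big(2B_2^{++}[I_j]-B_1^+[I_j]^2\big).
\]
Applied to $a$, the last sum has the form $\beta\int_s^tA_+(\tau')F(\tau')\,d\tau'$, with $\|F(\tau')\|\lesssim M^{-1/2}$ by \eqref{eq:B1}. By \eqref{eq:smooth}, it is $O(M^{-1/2})$. Letting $\beta\to0$ and then $M\to\infty$, we find $B_2^{++}a=\frac12(B_1^+)^2a+o(1)$.

Together with Lemma \ref{lem:area} and \eqref{eq:reduce}, this gives $B_2a=\frac12B_1^2a+o(1)$. Now use \eqref{eq:BB} with $I=I'=[s,t]$.
\end{proof}

\section{The Remainder}\label{sec:rem}

\begin{proof}[Proof of Proposition \ref{prop:rem}]
Let $\rho_n(h)=\sup_s\|\cR_{s,s+h}\|_n$. Iterating \eqref{eq:duhamel} three times gives $\rho_n(h)\le C^n\beta^2h$ for $h\le1$. With Proposition \ref{prop:iter}, we can therefore choose $\Lambda\ge1$ such that $x_n(h)=\Lambda^n(h/T)^{1/2}$ satisfies
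\[
\|B_1\|_n\le x_n(h),\quad\|B_2\|_n\le x_n(h)^2\quad(h\le T),\qquad\rho_n(h)\le\frac{x_n(h)^2}\ell\quad(h\le1).
\]
Since $U_t$ is an isometry, we also have $\rho_n\le2+x_n+x_n^2$. Put $\sigma_n=\rho_n/x_n^2$, and let $\sigma_*$ be its supremum over $n\ge1$ and $0<h\le T$. These bounds show that $\sigma_*$ is finite for each $\beta$.

Let $t_1$ be the midpoint of $[s,t]$. Write $B_i=B_i[s,t_1]$ and $B_i'=B_i[t_1,t]$. Since $B_2[s,t]=B_2+B_2'+B_1B_1'$, we have the identity
\[
\cR_{s,t}=\cR_{s,t_1}+\cR_{t_1,t}+\cR_{s,t_1}(B_1'+B_2')+U_s(B_1B_2'+B_2B_1'+B_2B_2').
\]
The operators $B_1$ and $B_2$ raise the degree by at most two and four. So for $2h\le T$ and $x=x_n(h)\le1$,
\[
\rho_n(2h)\le2\rho_n(h)+2x\,\rho_{n+4}(h)+3\Lambda^8x^3 .
\]
Dividing by $x_n(2h)^2=2x^2$ gives $\sigma_n(2h)\le\sigma_n(h)+2\Lambda^8x(1+\sigma_*)$. Apply this along $h/2,h/4,\dots$ until the length is at most one. We obtain
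\begin{equation}\label{eq:sigma}
\sigma_n(h)\le\frac1\ell+6\Lambda^8x_n(h)(1+\sigma_*)\qquad\text{whenever }x_n(h)\le1 .
\end{equation}

Let $x_*=1/(12\Lambda^8)$. If $x_n(h)\le x_*$, then \eqref{eq:sigma} gives $\sigma_n(h)\le\frac32+\frac12\sigma_*$. Otherwise the bound from the isometry gives $\sigma_n(h)\le4/x_*^2$. Hence $\sigma_*\le4/x_*^2$, uniformly in $\beta$.

Inserting this in \eqref{eq:sigma} yields $\rho_n\le x_n^2/\ell+Cx_n^3$ when $x_n\le1$. When $x_n\ge1$, we have $\rho_n\le4x_n^3$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We first combine the three main estimates.

\begin{proposition}\label{prop:gauge}
Uniformly for $0\le t\le\theta_0T$,
\[
U_ta=e^{iU_0\Theta_{0,t}}\,U_0a+o(1).
\]
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$. Split $[0,t]$ at times $t_j$ into at most $1+\theta_0/\eta$ intervals of length at most $\eta T$. Constants in this proof do not depend on $\eta$.

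For any $\Theta'=\Theta_{s',t'}$, Propositions \ref{prop:rem} and \ref{prop:deg} give
\[
U_{t_{j+1}}\Theta'-U_{t_j}\Theta'=O(\eta^{3/2})+o(1).
\]
Summing over $j$ gives $U_t\Theta'-U_0\Theta'=O(\eta^{1/2})+o(1)$. Since $\eta$ is arbitrary,
\begin{equation}\label{eq:frozen}
U_t\Theta'=U_0\Theta'+o(1),\qquad\text{uniformly in }t,s',t'.
\end{equation}

Let $\Theta_j=\Theta_{t_j,t_{j+1}}$. The same two propositions give
\[
U_{t_{j+1}}a=U_{t_j}\big[(1+i\Theta_j-\tfrac12\Theta_j^2)a\big]+O(\eta^{3/2})+o(1).
\]
By Lemma \ref{lem:theta}(i) and hypercontractivity, $\|\Theta_j^3a\|\lesssim\eta^{3/2}+o(1)$. So we may replace the Taylor polynomial by $e^{i\Theta_j}$.

For real random variables $X$ and $X'$, we have $\|e^{iX}-e^{iX'}\|_{L^4}^2\le2\|X-X'\|$. With \eqref{eq:frozen} and H\"older's inequality, we obtain
\[
U_{t_{j+1}}a=e^{iU_0\Theta_j}\,U_{t_j}a+O(\eta^{3/2})+o(1).
\]
The factors have modulus one, so the errors add. The phases add up to $\Theta_{0,t}$. The total error is $O(\eta^{1/2})+o(1)$, and $\eta$ is arbitrary.
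\end{proof}

We also need a Gaussian formula. Let $\Theta=\sum G_{xx'}:\!u_xu_{x'}\!:$, where $G$ is real, symmetric and Hilbert--Schmidt with eigenvalues $\mu_j$. Diagonalizing $G$ shows that, for real $f\in\ell^2$,
\begin{equation}\label{eq:gauss}
\E\,e^{i\Theta+i\langle f,u\rangle}=e^{-\frac12\langle f,(1-2iG)^{-1}f\rangle}\prod_j\frac{e^{-i\mu_j}}{(1-2i\mu_j)^{1/2}} .
\end{equation}
If $\E\Theta^2=2\sum\mu_j^2$ is bounded and $\max|\mu_j|=o(1)$, the product equals $e^{-\E\Theta^2/2}+o(1)$.

\begin{proof}[Proof of Theorem \ref{thm:phase}]
By \eqref{eq:wu}, $\mathsf a(t)=U_{c_\beta t}a+O(\beta)$. The first claim is Proposition \ref{prop:gauge}, used with $2\theta_0$ in place of $\theta_0$, and with $\vartheta(t)=U_0\Theta_{0,c_\beta t}$.

By Lemma \ref{lem:theta}(i) and additivity, the covariance of $\vartheta(\theta T)$ converges to that of $\sqrt{2\gamma(k_0)}\,W_\theta$. By Lemma \ref{lem:theta}(ii), we can apply \eqref{eq:gauss} to any real linear combination of finitely many of these phases. It shows that they are asymptotically Gaussian and independent of $a$. Finally, $a$ is a standard complex Gaussian, because $\varphi(k)\varphi(-k)=0$.
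\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define a contraction $\mathsf C(t)$ on $L^2(\T)$ by
\[
\langle\mathsf C(t)f,f'\rangle=\E\big[U_tI_1(f)\,\overline{U_0I_1(f')}\big],
\]
and put $\mathsf D(t)=\mathsf C(t)-e^{-\gamma t/T}$. Differentiating \eqref{eq:gauss} twice at $f=0$ gives
\[
\E[e^{i\Theta}u_xu_{x'}]=\E[e^{i\Theta}]\,\big((1-2iG)^{-1}\big)_{xx'} .
\]
Proposition \ref{prop:gauge} and Lemma \ref{lem:theta} therefore imply $\mathsf C(t)\varphi=e^{-\gamma(k_0)t/T}\varphi+o(1)$. Since $\gamma$ is continuous,
\begin{equation}\label{eq:packet}
\sup_{0\le t\le\theta_0T}\|\mathsf D(t)\varphi\|\to0 .
\end{equation}
This holds for each $k_0\in(0,\pi)$. By complex conjugation it also holds for each $k_0\in(-\pi,0)$.

The law of the process is invariant under $x\mapsto x+2$. So $\mathsf D(t)$ commutes with multiplication by $e^{2ik}$, and it has the form
\[
(\mathsf D(t)f)(k)=D_0(k)f(k)+D_1(k)f(k+\pi),\qquad|D_0|,|D_1|\le2 .
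\]
Then $\|\mathsf D(t)\varphi\|^2$ is the average of $|D_0(k)|^2+|D_1(k+\pi)|^2$ over $|k-k_0|\le\delta$. Integrate over $k_0$. By \eqref{eq:packet} and dominated convergence, $\|D_0\|+\|D_1\|\to0$, uniformly in $0\le t\le\theta_0T$.

Let $f_x(k)=e^{ikx}$, so that $u_x=I_1(f_x)$. Then $\E[u_x(t/c_\beta)u_y(0)]=\langle\mathsf C(t)e^{it\omega}f_x,f_y\rangle$, and the functions $e^{it\omega}f_x$ form an orthonormal basis. Hence
\begin{align*}
&\sum_x\Big|\E[u_x(t/c_\beta)u_y(0)]-\int e^{ik(x-y)+i\omega(k)t-\gamma(k)t/T}\db k\Big|^2\\
&\qquad=\|\mathsf D(t)^*f_y\|^2\le(\|D_0\|+\|D_1\|)^2\to0 .
\end{align*}
Now replace $t$ by $c_\beta t$; recall that $\theta_0$ is arbitrary. The factor $c_\beta$ in the damping term changes the integral by $O(\beta)$ in $\ell^2$. By \eqref{eq:wu}, replacing $u$ by $w$ also costs $O(\beta)$ in $\ell^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kin}]
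Let $\Psi(t)=\sum_{y\in\{0,1\}}\sum_x(\E[w_x(t)w_y(0)])^2$. Take an independent copy $w'$ of the process, and set $X_n=\sum_{x=0}^{2n-1}w_xw'_x$. Then
\[
\Psi(t)=\lim_{n\to\infty}n^{-1}\E[X_n(t)X_n(0)] .
\]
So the continuous function $\Psi\ge0$ is even and positive definite. It is the Fourier transform of a positive measure $\mu$, and its Fej\'er means are
\[
\mathsf M(L)=\frac1L\int_{-L}^L\Big(1-\frac{|t|}L\Big)\Psi(t)\,dt=\int\Big(\frac{\sin(L\xi/2)}{L\xi/2}\Big)^2d\mu(\xi).
\]
They satisfy $\mathsf M(jL)\le\mathsf M(L)$ for all integers $j\ge1$. Take $L=\theta_0T$, and choose $j$ with $2\tau_0\le\beta^2jL\le3\tau_0$. This is possible for small $\beta$, and it gives
\[
\int_0^{\tau_0}\Psi(\beta^{-2}\tau)\,d\tau\le3\tau_0\,\mathsf M(\theta_0T).
\]
By Theorem \ref{thm:main},
\[
\limsup_{\beta\to0}\mathsf M(\theta_0T)\le\frac4{\theta_0}\int_0^{\theta_0}\!\int_\T e^{-2\gamma(k)\theta}\db k\,d\theta .
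\]
The right side tends to zero as $\theta_0\to\infty$.
\end{proof}

\end{document}
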